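\documentclass[11pt,fleqn]{article}

\usepackage[left=1.3in,right=1.3in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sheafhom}{\mathscr{H}\!om}
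\newcommand{\sheafext}{\mathscr{E}\!xt}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\title{Global resolutions of coherent analytic sheaves\\on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Schuster proved that every coherent sheaf on a compact complex surface has a finite resolution by holomorphic vector bundles, and Voisin showed that this fails on a general complex torus of dimension three.
We determine exactly which compact K\"ahler threefolds, and which compact K\"ahler $n$-folds of algebraic dimension $n-1$, have this resolution property.
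They are those that are projective, or fibre over a curve with projective fibres, or are projective over a normal surface without curves.
On all the others, vector bundles do not even span the rational Grothendieck group of coherent sheaves.
These include elliptic fibre bundles over projective surfaces.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{History and motivation}

On a projective manifold, one defines the Chern classes of a coherent sheaf by resolving it by vector bundles and applying the Whitney formula.
On a general complex manifold, resolutions are only known to exist locally, and a good deal of work has gone into finding substitutes.
Green \cite{Gre80} glued local resolutions into a complex of vector bundles on the \v{C}ech nerve of a Stein cover, and Hosgood \cite{Hos20} developed this into an $(\infty,1)$-categorical setting for Chern--Weil theory.
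Other substitutes are the twisting cochains of O'Brian, Toledo, and Tong \cite{OTT85}, the d\'evissage of Grivaux \cite{Gri10}, and the superconnections used by Bismut, Shen, and Wei \cite{BSW23}.
Behind all of these lies a more basic question: \emph{on which compact complex manifolds do global resolutions exist?}

\bigskip

Two things are known about this question for non-algebraic manifolds.
Schuster \cite{Sch82} proved that resolutions exist on every compact surface.
Voisin \cite[Appendix]{Voi02}, answering a question of Illusie, proved that the ideal sheaf of a point on a general torus of dimension at least three has none.
Her argument applies to K\"ahler $n$-folds $(X,\omega)$ that have no non-zero Hodge classes of degree two, and whose Hodge classes of degree four are orthogonal to $\omega^{n-2}$.
Such manifolds contain no subvarieties of codimension one or two.
To our knowledge, no criterion was available between these extremes, even for tori of dimension three.

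One might guess that the failure is caused by a shortage of subvarieties, and that a manifold assembled from curves and surfaces by fibrations should have resolutions.
This turns out to be false.
A K\"ahler threefold fibred in abelian surfaces over a curve always has resolutions, whereas a K\"ahler threefold fibred in elliptic curves over an abelian surface usually does not.

\bigskip

Our methods have several sources.
Elementary transformations along projective divisors are a classical way to make vector bundles, and were used on non-projective schemes by Perling and Schr\"oer \cite{PS17}.
Our treatment of singular surfaces adapts the gluing method of Schr\"oer and Vezzosi \cite{SV04} and Gross \cite{Gro12}.
Our main obstruction is a relative form of generic vanishing \cite{GL87}, phrased in terms of what are essentially spectral covers \cite{FMW99,BHT13}; a related rigidity of bundles on certain non-K\"ahler elliptic fibrations was found by Verbitsky \cite{Ver05}.
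The idea of extracting multisections from Hodge classes appears in the work of Lin \cite{Lin20}.
For simple tori we follow Voisin.
Finally, we rely throughout on the structure theory of K\"ahler manifolds of Campana and Fujiki.

\subsection{Purpose and overview}

The purpose of this paper is to answer the question completely for K\"ahler manifolds of dimension three, and for K\"ahler manifolds of algebraic codimension one in any dimension.
Our contributions are as follows.
\begin{enumerate}
\item Let $X$ be a compact K\"ahler manifold with $\dim X=3$, or with algebraic dimension $a(X)\geq\dim X-1$.
Then every coherent sheaf on $X$ has a global resolution \emph{if and only if} $X$ is projective, or fibres over a curve with projective general fibre, or has a projective fibration onto a normal surface without curves (Theorem~\ref{thm:main}).
\item These conditions are sufficient for every compact K\"ahler manifold, of any dimension (Theorems~\ref{thm:curve} and~\ref{thm:surface}).
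\item When a manifold as in the first item satisfies none of the conditions, the ideal sheaf of a very general point is not a quotient of a vector bundle, and the classes of vector bundles do not span $K_0(X)\otimes\QQ$.
So there is no intermediate behaviour.
Either Green's classes can always be computed from a global resolution, or the Chern character of a coherent sheaf cannot be defined from that of vector bundles by additivity at all.
\end{enumerate}

In Section~\ref{sec:prelim} we collect the results on K\"ahler manifolds that we use.
In Section~\ref{sec:construct} we construct resolutions.
The main point is that a fibration $X\to C$ with projective fibres need not carry a relatively ample line bundle, but the projections of $X\times_CX$ do, and that over a curve this is enough.
In Section~\ref{sec:obstruct} we develop the obstructions.
In Section~\ref{sec:classify} we show that the constructions and the obstructions together cover every case, and we give some consequences and examples.

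\section{Preliminaries}\label{sec:prelim}

Manifolds and varieties are compact and irreducible, except when we explicitly work over a disc.

\subsection{Conventions and notation}

A property holds at a \define{general} (resp.\ \define{very general}) point if it holds outside a finite (resp.\ countable) union of proper subvarieties.
A \define{fibration} is a surjective holomorphic map with connected fibres.
Given $f\colon Y\to B$ and a subvariety $W\subset B$, we write $Y_W=f^{-1}(W)$.
A \define{multisection over $W$} is a subvariety of $Y$ that maps generically finitely onto $W$; if we do not name $W$, then $W=B$.

The cycle space of a K\"ahler manifold has countably many irreducible components, all compact.
These components have K\"ahler desingularisations, as do subvarieties, generically finite covers, and meromorphic images of K\"ahler manifolds \cite{Fuj82,Var89}.
We always choose such desingularisations.
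Hodge structures are rational, and Tate twists are omitted.

We write $K_0(X)$ for the Grothendieck group of coherent sheaves, $\CC_x$ for the skyscraper sheaf at $x$, and $K^\vee$ for the derived dual of a perfect complex $K$.

\begin{definition}
A coherent sheaf is \define{bundle-generated} if it is a quotient of a holomorphic vector bundle.
A variety has the \define{resolution property} if all of its coherent sheaves are bundle-generated.
On a manifold, by the syzygy theorem, this is the same as the existence of finite locally free resolutions.

A manifold $X$ \define{lacks vector bundles} if the classes of vector bundles do not span $K_0(X)\otimes\QQ$ and, moreover, the ideal sheaf of a very general point is not bundle-generated.
\end{definition}

\subsection{Moishezon morphisms and the coreduction}

A proper morphism is \define{projective} if it admits a relatively ample line bundle, and \define{Moishezon} if it is bimeromorphic over its base to a projective morphism.
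When the source is smooth, the latter means that there is a relatively big line bundle.
Moishezon morphisms of varieties are stable under composition, and a variety that is dominated over $B$ by one that is Moishezon over $B$ is again Moishezon over $B$ \cite{Fuj82}.

\begin{theorem}\label{thm:known}
The following results are known.
\begin{enumerate}[(a)]
\item \textup{\cite{Cam81}}
A K\"ahler manifold $X$ has an almost holomorphic fibration $X\dashrightarrow R$, its \define{coreduction}, whose general fibre is projective, and which contracts every irreducible curve through a very general point.
If a fibration of K\"ahler manifolds has projective base, projective general fibre, and a multisection, then its total space is projective.
\item \textup{\cite{Cam80,Fuj82}}
Let $\mathcal T$ be a subvariety of the cycle space of $X$ whose general member is reduced and irreducible, and let $I\subset\mathcal T\times X$ be the incidence variety.
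Then $I\to X$ is Moishezon.
\item \textup{\cite[Theorem~10.1]{CP00}}
A surjective Moishezon morphism between (not necessarily compact) complex manifolds, with K\"ahler source, is projective locally on the base.
\item \textup{\cite[Theorem~3.1]{CH24}}
A Moishezon fibration from a K\"ahler manifold onto a normal K\"ahler variety is projective.
\item \textup{\cite[Theorem~1.2]{CHP16}, completed by \cite{DO25,GP24}}
Let $X$ be a K\"ahler threefold that is \define{simple}: no curve or surface passes through a very general point.
Then $X$ is bimeromorphic to the quotient of a torus by a finite group.
\end{enumerate}
\end{theorem}

\begin{definition}
We write $d(X)$ for the dimension of the base $R$ of the coreduction.
\end{definition}

Equivalently, $d(X)$ is the least codimension of a Moishezon subvariety through a very general point.
It is thus invariant under generically finite dominant maps.
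An almost holomorphic map to a curve is holomorphic, so $d(X)\leq1$ if and only if $X$ is projective or fibres over a curve with projective general fibre.

\begin{lemma}\label{lem:degree}
Let $f\colon Y\to B$ be a fibration of manifolds whose general fibre is an elliptic curve.
Then $f$ has a multisection if and only if some line bundle on $Y$ has non-zero degree on the general fibre.
\end{lemma}
\begin{proof}
A multisection is a divisor of positive degree.
Conversely, let $L$ have degree $e>0$.
Consider the evaluation map from $f^*f_*L$ to the sheaf of relative $(e-1)$-jets of $L$.
The support of its cokernel is analytic, and meets a general fibre in the $e^2$ points $y$ at which $\OO(ey)\cong L$.
\end{proof}

\section{Constructing resolutions}\label{sec:construct}

\subsection{Fibrations over a curve}

In this subsection, $f\colon X\to C$ is a fibration from a K\"ahler manifold of dimension at least two onto a smooth curve, with projective general fibre.
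Let $Z$ be a desingularisation of the main component of $X\times_CX$ that is an isomorphism over the smooth fibres, and let $p,q\colon Z\to X$ be the projections.

\begin{lemma}\label{lem:Z}
The maps $p$ and $q$ are projective, and $f$ is projective locally on $C$.
\end{lemma}
\begin{proof}
We begin with an argument of Campana.
Any two points of a projective fibre lie on an irreducible curve in that fibre.
By countability, there is a family $\mathcal T$ of curves in the fibres of $f$, as in Theorem~\ref{thm:known}(b), such that the main component $J$ of $I\times_{\mathcal T}I$ dominates $Z$.
Each projection $J\to I$ is a family of curves with a section, and so is Moishezon.
Since $I\to X$ is also Moishezon, so are $p$ and $q$.
They are then projective by Theorem~\ref{thm:known}(d).

Given $c\in C$, choose a small disc $\Delta'\to X$ that is finite over a disc $\Delta\subset C$ around $c$.
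The main component of the pullback of $q$ to $\Delta'$ is projective over $\Delta$, and $p$ maps it onto $X_\Delta$.
So $X_\Delta\to\Delta$ is Moishezon, and Theorem~\ref{thm:known}(c) applies.
\end{proof}

\begin{definition}
A \define{fibral divisor} is the pullback to $X$ of an effective divisor on $C$.
A coherent sheaf on $X$ is \define{vertical} if it is supported on finitely many fibres.
\end{definition}

By Lemma~\ref{lem:Z}, every fibral divisor, with its possibly non-reduced structure, is a projective scheme.
Every vertical sheaf is annihilated by the ideal of some fibral divisor.
Since $f$ is proper, a coherent sheaf is vertical as soon as it vanishes near one fibre.

\begin{lemma}\label{lem:vertical}
Vertical sheaves are bundle-generated.
\end{lemma}
\begin{proof}
A coherent sheaf on a fibral divisor $i\colon D\to X$ is a quotient of a sum of copies of $A^{-1}$, for some very ample line bundle $A$ on $D$.
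Choose a surjection $\OO_X^{\oplus m}\to i_*A$.
Its kernel $U$ is locally free, because $i_*A$ has projective dimension one.
Dualising gives a surjection $U^*\to\sheafext^1(i_*A,\OO_X)=i_*A^{-1}(D)$, so $i_*A^{-1}$ is a quotient of $U^*(-D)$.
\end{proof}

\begin{lemma}\label{lem:cokernel}
If a vector bundle $V$ maps to a coherent sheaf $\sF$ with vertical cokernel, then $\sF$ is bundle-generated.
\end{lemma}
\begin{proof}
Choose a fibral divisor $D$ whose ideal annihilates the cokernel, and set $\sN=V(D)\times_{\sF(D)}\sF$.
The image of $\sF\to\sF(D)$ is contained in that of $V(D)$, so $\sN\to\sF$ is surjective.
The natural map $V\to\sN$ is injective, and is an isomorphism away from $D$.
By Lemma~\ref{lem:vertical}, there is a surjection $V'\to\sN/V$ from a vector bundle.
Then $\sN\times_{\sN/V}V'$ is an extension of $V'$ by $V$, hence a vector bundle, and it surjects onto $\sN$.
\end{proof}

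The next lemma says that a vector bundle can be extended across finitely many fibres once we add a trivial summand.

\begin{lemma}\label{lem:extend}
Let $\sG$ be a coherent sheaf that is locally free away from finitely many fibres.
Then some vector bundle maps to $\sG$ with vertical cokernel.
\end{lemma}
\begin{proof}
We consider morphisms $K\to\sG$ in the derived category that are isomorphisms away from finitely many fibres, where $K$ is perfect of Tor-amplitude in $[-e,0]$ and $e\geq1$.
The identity of $\sG$ is one, with $e=\dim X$.
We show how to lower $e$.

The sheaf $\sH^e(K^\vee)$ is vertical, so it is annihilated by the ideal of a fibral divisor $i\colon D\to X$.
Set $M=Li^*K^\vee(D)$.
In the triangle
\[
K^\vee\to K^\vee(D)\to i_*M\to K^\vee[1]
\]
the first arrow is zero on $\sH^e$, so $i_*\sH^{e-1}(M)\to\sH^e(K^\vee)$ is surjective.
Choose a line bundle $A$ on $D$ so ample that $A(D)$ is globally generated, and that all the cohomology sheaves of $M\otimes A$ are globally generated and have no higher cohomology.
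There is then a morphism $(A^{-1})^{\oplus N}[1-e]\to M$ that is surjective on $\sH^{e-1}$.
This gives a morphism
\[
u\colon i_*(A^{-1})^{\oplus N}[-e]\to K^\vee
\]
that is surjective on $\sH^e$.
Its dual is a morphism $K\to\sQ[e-1]$, where $\sQ=i_*A(D)^{\oplus N}$.
Let $K'\to K$ be the fibre of this morphism.

Since $\sQ$ has Tor-amplitude in $[-1,0]$, the complex $K'$ has Tor-amplitude in $[-e,\max(0,2-e)]$.
But $K'^\vee$ is the cone of $u$, so $\sH^e(K'^\vee)=0$, and the lower bound improves to $1-e$.
If $e\geq2$, then we replace $K$ by $K'$ and repeat.

If $e=1$, then choose a surjection $\OO_X^{\oplus m}\to\sQ$, and let $V$ be the fibre of $K\oplus\OO_X^{\oplus m}\to\sQ$.
It is an extension of $\OO_X^{\oplus m}$ by $K'$, so it has Tor-amplitude in $[0,1]$, and $\sH^1(V)=0$ by surjectivity.
Thus $V$ is a vector bundle.
Away from finitely many fibres, the composite $V\to K\to\sG$ is the projection $\sG\oplus\OO_X^{\oplus m}\to\sG$.
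\end{proof}

\begin{theorem}\label{thm:curve}
A K\"ahler manifold that fibres over a curve with projective general fibre has the resolution property.
\end{theorem}
\begin{proof}
Let $\sF$ be coherent.
By Lemmas~\ref{lem:cokernel} and~\ref{lem:extend}, it suffices to find a morphism $\sG\to\sF$ of coherent sheaves and a fibre $X_c$ near which $\sG$ is locally free and the morphism is surjective.

Choose a smooth fibre $X_c$ near which $\sF$ is flat over $C$.
All sheaves and morphisms below are defined globally, but all \emph{assertions} about them are made near $X_c$ or near $Z_c=X_c\times X_c$.
There, $p$ and $q$ are smooth, and $p^*\sF$ is flat with respect to $q$.
By Lemma~\ref{lem:Z}, there are a $q$-ample line bundle $L$ and a $p$-ample line bundle $M$ on $Z$.

For $k\gg0$, by relative Serre vanishing and base change, the sheaf $q_*(p^*\sF\otimes L^k)$ is locally free, and
\[
\mathscr E:=q^*q_*(p^*\sF\otimes L^k)\otimes L^{-k}\longrightarrow p^*\sF
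\]
is surjective.
Now push forward along the other projection.
For $m\gg0$, the sheaves $p_*(\mathscr E\otimes M^m)$ and $\sN=p_*M^m$ are locally free, with $\sN\neq0$, and in the diagram
\[
p_*(\mathscr E\otimes M^m)\longrightarrow p_*(p^*\sF\otimes M^m)\longleftarrow\sF\otimes\sN
\]
the left arrow is surjective and the right arrow is an isomorphism.
So the fibre product $\sG'$ of this diagram is locally free and surjects onto $\sF\otimes\sN$.
We take $\sG=\sG'\otimes\sN^*$, mapping to $\sF$ by evaluation.
\end{proof}

\subsection{Surfaces without curves}

Let $S$ be a normal surface that contains no curves.
Every coherent sheaf on $S$ is then locally free outside a finite set.
Schuster's theorem does not cover singular $S$, so we give a proof.

\begin{lemma}\label{lem:glue}
Let $\sF$ and $\sK$ be coherent sheaves of positive rank on $S$, and let $\Sigma$ be a finite set outside which $S$ is smooth and $\sF$ and $\sK$ are locally free.
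Let $e_x\in\Ext^1(\sF_x,\sK_x)$ be given for each $x\in\Sigma$.
Then there is an extension
\[
0\to\sK\to\sM\to\sF'\to0
\]
inducing the classes $e_x$, where $\sM$ is locally free outside $\Sigma$, and $\sF'\subset\sF$ is a subsheaf that equals $\sF$ outside a finite set disjoint from $\Sigma$.
\end{lemma}
\begin{proof}
The obstruction to realising the $e_x$ by a global extension of $\sF$ is a class $o$ in
\[
\HH^2(S,\sheafhom(\sF,\sK))=\Hom(\sheafhom(\sF,\sK),\omega_S)^*.
\]
We cancel it by the Cayley--Bacharach argument (cf.\ \cite[\S5.1]{HL10}).

Let $y\notin\Sigma$, and let $\sF'$ be the kernel of a surjection $\varphi\colon\sF\to\CC_y$.
Then $\sheafhom(\sF',\sK)=\sheafhom(\sF,\sK)$, and $\Ext^1(\sF'_y,\sK_y)$ is the fibre $\sK(y)$, once we trivialise $\omega_S$ at $y$.
A non-zero element $v$ of this fibre defines the sum of a Koszul extension and a split extension of free modules, so its middle term is free.
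Its contribution to the obstruction is the functional $s\mapsto s(y)(v\otimes\varphi)$.

Since $\omega_S$ is torsion-free, a non-zero $s$ vanishes at only finitely many points.
So we can successively choose triples $(y_j,\varphi_j,v_j)$, with the $y_j$ distinct, whose functionals form a basis.
Write $-o$ in this basis, discard the triples whose coefficient is zero, and absorb the other coefficients into the $v_j$.
For $\sF'=\bigcap_j\Ker\varphi_j$, the local classes $e_x$ and $v_j$ then have total obstruction zero.
\end{proof}

\begin{theorem}\label{thm:surface}
A normal surface $S$ without curves has the resolution property, and so does any variety with a projective morphism to $S$.
\end{theorem}
\begin{proof}
Let $\sF$ be coherent on $S$; we may assume that it has positive rank.
Choose a finite set $\Sigma$ outside which $S$ is smooth and $\sF$ is locally free.
For some $r\geq\rk\sF+2$, choose sequences $0\to N_x\to\OO_{S,x}^{\oplus r}\to\sF_x\to0$ for all $x\in\Sigma$.
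By \cite[VII, \S4.9, Theorem~6]{Bou}, there are exact sequences
\[
0\to\OO_{S,x}^{\oplus t}\to N_x\to I_x\to0,\qquad t=r-\rk\sF-1,
\]
with $I_x$ torsion-free of rank one.
Comparing divisor classes shows that $I_x^{**}$ is the stalk at $x$ of the reflexive sheaf $\Lambda=(\bigwedge^{\rk\sF}\sF)^*$.
So the $I_x$ are the stalks of a subsheaf $\mathscr I\subset\Lambda$ that equals $\Lambda$ outside $\Sigma$.

Applying Lemma~\ref{lem:glue} to $\mathscr I$ and $\OO_S^{\oplus t}$ gives a sheaf $\sK$, locally free outside $\Sigma$, with stalks $N_x$.
Applying it to $\sF$ and $\sK$ gives a vector bundle $V$ and a map $V\to\sF$ that is surjective outside a finite set $\Sigma'$ disjoint from $\Sigma$.
Repeating the construction with $\Sigma\cup\Sigma'$ in place of $\Sigma$ gives a map $V'\to\sF$ that is surjective along $\Sigma'$.
Then $V\oplus V'\to\sF$ is surjective.

If $L$ is relatively ample for $g\colon X\to S$, then a coherent sheaf $\sG$ on $X$ is a quotient of $g^*g_*(\sG\otimes L^k)\otimes L^{-k}$ for $k\gg0$, and so is bundle-generated.
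\end{proof}

\section{Obstructions}\label{sec:obstruct}

\subsection{The motivating example}

We first describe the mechanism in the simplest case; the proofs follow in the next two subsections.
Let $g\colon T\to A$ be a non-algebraic torus that is an extension of a simple abelian surface by an elliptic curve.
The only curves in $T$ are the fibres of $g$, since any other curve would generate an abelian subvariety surjecting onto $A$.

If $V$ is a vector bundle and $P\in\Pic^0(T)$ is general, then $Rg_*(V\otimes P)$ is locally given by a generically invertible square matrix.
Its support is therefore a divisor $\Gamma$, and Riemann--Roch shows that $[\Gamma]$ is the pushforward of a Hodge class.
This forces $g$ to have a multisection over each component of $\Gamma$, so $\Gamma$ is empty.
Hence $\chi(T,V)=0$ for every vector bundle $V$, whereas $\chi(T,\CC_x)=1$.

In general the Euler characteristic is too crude an invariant, and we replace it by a multiplicity along a subvariety of the base.

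\subsection{Torus bundles}

\begin{definition}
A \define{standard torus bundle} is a projection $g\colon Y=B\times_{T/F}T\to B$, where $F\subset T$ are complex tori and $B$ is a K\"ahler manifold with a holomorphic map to $T/F$.
We write $P$ for an element of $\Pic^0(T)$, and also for its pullback to $Y$.
A statement holds for \define{general $P$} if it holds whenever $P|_F$ lies outside some finite subset of $\Pic^0(F)$.
\end{definition}

The manifold $Y$ is K\"ahler, and the relative tangent bundle of $g$ is trivial.
Since $\Pic^0(T)\to\Pic^0(F)$ is surjective, there is always a $P$ that is general for finitely many given statements.

\begin{lemma}\label{lem:split}
If the exact sequence of Hodge structures
\[
0\to\HH^1(B)\to\HH^1(Y)\to\HH^1(F)\to0
\]
splits, then $g$ has a multisection.
\end{lemma}
\begin{proof}
A multiple of the splitting is induced by a holomorphic map $Y\to F$, factoring through the Albanese torus, that is an isogeny on each fibre of $g$.
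The preimage of a point is a finite cover of $B$.
\end{proof}

\begin{lemma}\label{lem:model}
Let $f\colon X\to B$ be a fibration of K\"ahler manifolds whose very general fibre is bimeromorphic to a torus, and whose monodromy on $\HH^1$ is finite.
Then there are a generically finite cover $\tilde B\to B$, a standard torus bundle $Y\to\tilde B$, and generically finite surjections of manifolds $X\leftarrow\tilde X\to Y$ over $B$.
\end{lemma}
\begin{proof}
Take a finite branched cover of $B$ that kills the monodromy, and desingularise to obtain a fibration $\tilde X\to\tilde B$.
By the global invariant cycle theorem (\cite[4.1.1]{Del71}, which also holds for K\"ahler manifolds), $\HH^1(\tilde X)$ surjects onto $\HH^1$ of a smooth fibre.
So the Albanese map $\tilde X\to T$ sends a general fibre generically finitely onto a translate of a fixed subtorus $F$.
It induces a meromorphic map $\tilde B\dashrightarrow T/F$, which is holomorphic because its target is a torus.
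We take $Y=\tilde B\times_{T/F}T$.
\end{proof}

\begin{lemma}\label{lem:hodge}
Let $g\colon Y\to B$ be a standard torus bundle, with $B$ projective and $F$ an elliptic curve.
Suppose that $\gamma\in\HH^4(Y)$ is a Hodge class and that $g_*\gamma$ is the class of an effective divisor $\Gamma$.
Then $g$ has a multisection over every component of $\Gamma$.
\end{lemma}
\begin{proof}
We may assume that $\dim B\geq2$.
The morphism of Hodge structures
\[
\varphi\colon\HH^1(Y)\to\HH^3(B),\qquad u\mapsto g_*(u\smile\gamma)
\]
restricts on $\HH^1(B)$ to the cup product with $[\Gamma]$.
As $B$ is projective, $\HH^3(B)$ is semisimple, so we can choose a projection $\rho$ of it onto $\varphi(\HH^1(B))$.
The Hodge substructure $H=\Ker(\rho\varphi)$ surjects onto $\HH^1(F)$, and $H\cap\HH^1(B)$ is the kernel of the cup product with $[\Gamma]$.

A holomorphic $1$-form $\beta$ in this kernel satisfies $\int_\Gamma i\beta\wedge\bar\beta\wedge\omega^{\dim B-2}=0$, where $\omega$ is a K\"ahler form.
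The integrand is non-negative and $\Gamma$ is effective, so $\beta$ vanishes on a desingularisation $\Gamma'$ of any component of $\Gamma$.
Hence $H\to\HH^1(Y\times_B\Gamma')$ factors through $\HH^1(F)$.
This splits the sequence of Lemma~\ref{lem:split} over $\Gamma'$.
\end{proof}

\subsection{Generic vanishing}

\begin{definition}
Let $g\colon Y\to B$ be a standard torus bundle.
For $b\in B$, let $k(b)$ be the largest dimension of a subvariety through $b$ over which $g$ has a multisection.
We say that \define{generic vanishing holds at $b$} if, for every coherent sheaf $\sG$ on $Y$ and for general $P$,
\begin{enumerate}[(V1)]
\item the support of $Rg_*(\sG\otimes P)$ has dimension at most $k(b)$ at $b$;
\item if $\sG$ is locally free near $Y_b$, then $Rg_*(\sG\otimes P)$ vanishes near $b$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:fibrewise}
Suppose that $F$ is an elliptic curve and that $g$ has no multisection.
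Let $\sG$ be coherent on $Y$.
Then, for general $P$, the sheaf $\sG\otimes P$ has no cohomology on the general fibre.
\end{lemma}
\begin{proof}
No proper analytic subset of $Y$ surjects onto $B$, so every coherent sheaf is locally free along the general fibre.
It has degree zero there, by Lemma~\ref{lem:degree} applied to its determinant.
So it suffices to show that $g_*(\sG\otimes P)$ has rank zero for general $P$.

Suppose that $P_0,\ldots,P_r$ are pairwise non-isomorphic on $F$, where $r=\rk\sG$, and that each $g_*(\sG\otimes P_j)$ has positive rank.
The image of
\[
\bigoplus_jg^*g_*(\sG\otimes P_j)\otimes P_j^{-1}\longrightarrow\sG
\]
is coherent.
On the general fibre, it is thus a quotient of degree zero of a polystable bundle of degree zero, and so is isomorphic to a direct summand of that bundle.
Each $P_j^{-1}$ maps to it non-trivially, so its rank exceeds $r$, which is absurd.
\end{proof}

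\begin{theorem}\label{thm:gv}
Suppose that $F$ is an elliptic curve, and that $B$ is projective or is a surface.
Then generic vanishing holds at every $b\in B$ such that $k(b)\leq\dim B-2$.
\end{theorem}
\begin{proof}
Write $k=k(b)$.
Property (V1) makes sense for bounded complexes with coherent cohomology, and is stable under cones.
We prove it by induction on $\dim g(\Supp\sG)$.
After filtering $\sG$, we may assume that it is a sheaf on $Y_W$ for some subvariety $W\subset B$.
There is nothing to prove unless $b\in W$ and $\dim W>k$.

By the flattening theorem \cite{Hir75}, there is a projective desingularisation $\mu\colon W'\to W$ such that the strict transform $\sG'$ of $\sG$ on $Y'=Y\times_BW'$ is flat over $W'$.
The natural map from $\sG$ to the derived pushforward of $\sG'$ is an isomorphism over a dense Zariski open subset of $W$.
By induction, it thus suffices to show that $\mu(\Supp K)$ has dimension at most $k$ at $b$, where $K=Rg'_*(\sG'\otimes P)$ and $g'\colon Y'\to W'$ is the projection.

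By flatness, $K$ is locally a two-term complex of free modules.
Since $\dim W>k$, the bundle $g'$ has no multisection, so Lemma~\ref{lem:fibrewise} shows that $K$ is generically exact for general $P$.
Its support is then that of the effective divisor $\Gamma$ defined by its determinant.
By the Grothendieck--Riemann--Roch theorem \cite{OTT85,BSW23},
\[
[\Gamma]=-c_1(K)=-g'_*\ch_2(\sG'\otimes P),
\]
and $\ch_2(\sG'\otimes P)$ is a Hodge class.

If $W'$ is projective, then Lemma~\ref{lem:hodge} gives a multisection over each component $\Gamma_i$ of $\Gamma$.
Restricting it to a general linear section of $\Gamma_i$ of suitable dimension gives a multisection over $\mu(\Gamma_i)$.
So any $\mu(\Gamma_i)$ that contains $b$ has dimension at most $k$, as required.

Otherwise $W=B$ is a non-projective surface, and $k=0$.
Only finitely many irreducible curves in such a surface pass through $b$ \cite[IV.8, VI.5]{BHPV04}.
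Let $\Gamma_0\subset W'$ be the strict transform of one of them.
There is no multisection over $\Gamma_0$, so we can apply Lemma~\ref{lem:fibrewise} to the pullback of $\sG'$ over the normalisation of $\Gamma_0$.
By base change, $\Gamma_0$ is not contained in $\Gamma$ for general $P$.
This proves (V1).

If $\sG$ is locally free near $Y_b$, then $Rg_*(\sG\otimes P)$ is a two-term complex of free modules near $b$.
By (V1), its support has codimension at least two at $b$.
So it is given by a square matrix whose determinant does not vanish near $b$, which proves (V2).
\end{proof}

\begin{lemma}\label{lem:H0}
Let $V$ be a vector bundle on a two-dimensional torus $F$ without curves.
Then $\HH^0(F,V\otimes P)=\HH^2(F,V\otimes P)=0$ for all but finitely many $P\in\Pic^0(F)$.
\end{lemma}
\begin{proof}
In the category of coherent sheaves modulo those of finite support, $V$ has finite length.
Line bundles are simple objects of this category, and non-isomorphic ones remain so, by Hartogs' theorem.
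So only finitely many line bundles map non-trivially to $V$.
For $\HH^2$, use Serre duality.
\end{proof}

\begin{lemma}\label{lem:gv2}
Suppose that $B$ is a curve, that $F$ is a two-dimensional torus without curves, and that $g$ has no multisection.
Then no proper analytic subset of $Y$ surjects onto $B$, and generic vanishing holds at every point.
\end{lemma}
\begin{proof}
A curve surjecting onto $B$ would be a multisection, and a surface doing so would meet the general fibre in a curve.
This proves the first claim.

Let $\sG$ be coherent.
The map $u\mapsto g_*(u\smile\ch_2\sG)$ from $\HH^1(Y)$ to $\HH^1(B)$ is a morphism of Hodge structures, and restricts on $\HH^1(B)$ to multiplication by $\int_F\ch_2\sG$.
By Lemma~\ref{lem:split}, this number is zero.
So, if $\sG$ is locally free near $Y_b$, then $\chi(Y_b,\sG\otimes P)=0$, and Lemma~\ref{lem:H0} gives (V2).
Every coherent sheaf is locally free near a general fibre, so (V1) follows.
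\end{proof}

\begin{theorem}\label{thm:transfer}
Let $g\colon Y\to B$ be a standard torus bundle whose fibre is an elliptic curve or a two-dimensional torus without curves.
Suppose that no proper analytic subset of $Y$ surjects onto $B$, and that generic vanishing holds at a very general point.
If $X\xleftarrow{\pi}\tilde X\xrightarrow{h}Y$ are generically finite surjections of manifolds, then $X$ lacks vector bundles.
\end{theorem}
\begin{proof}
Let $b$ be very general.
Then $Y_b$ misses the images under $h$ of the ramification loci of $h$ and $\pi$.
So, near $Y_b$, the functor $\Phi=Rh_*L\pi^*$ agrees with $h_*\pi^*$, and it takes vector bundles to locally free sheaves.

\emph{The ideal sheaf of a point.}
A very general point $x\in X$ lies in $\pi(h^{-1}(Y_b))$ for such a $b$.
Suppose that $V\to\OO_X$ is a map of vector bundles with cokernel $\CC_x$.
Applying $\Phi$ and restricting to $Y_b$ gives an exact sequence
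\[
0\to\sK\to V_1\to V_0\to\sQ\to0
\]
on $Y_b$, where $V_0$ and $V_1$ are vector bundles and $\sQ\neq0$ has finite support.
By (V2) and base change, $V_0\otimes P$ and $V_1\otimes P$ have no cohomology for general $P$.
Hence $\HH^2(Y_b,\sK\otimes P)\cong\HH^0(Y_b,\sQ\otimes P)\neq0$.
This is impossible if $Y_b$ is a curve.
If it is a surface, then $\sK$ is reflexive and so locally free, and we contradict Lemma~\ref{lem:H0}.

\emph{The Grothendieck group.}
Choose a subvariety $W\ni b$ of dimension $k=k(b)$, and a multisection $M$ over $W$.
For $\sG$ coherent on $Y$, and $P$ general for $\sG$, property (V1) shows that $W$ is either a component of the support of $Rg_*(\sG\otimes P)$ or not contained in it.
So the number
\[
\nu_P(\sG)=\sum_i(-1)^i\operatorname{mult}_WR^ig_*(\sG\otimes P)
\]
is defined, where $\operatorname{mult}_W$ is the length along $W$.
It depends only on the germ of $\sG$ along $Y_b$.
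It is additive on any short exact sequence for whose terms $P$ is general, and we extend it to complexes by alternating sums.
By (V2), $\nu_P(\Phi V)=0$ for every vector bundle $V$ on $X$ and general $P$.

Let $\tilde M$ be a component of $h^{-1}(M)$ that meets $h^{-1}(Y_b)$, and let $\sQ=\OO_{\pi(\tilde M)}$.
Near $Y_b$, the complex $\Phi\sQ$ is a sheaf whose support has dimension $k$ and contains $M$.
Over a general point of $W$ near $b$, this support is finite and non-empty.
Thus $\nu_P(\Phi\sQ)>0$.

If a non-zero multiple of $[\sQ]$ were an integral combination of classes of vector bundles, then $\Phi$ would give a relation in $K_0(Y)$.
This relation would follow from finitely many short exact sequences.
Choosing $P$ general for all of their terms, we would find that $\nu_P(\Phi\sQ)=0$, which is a contradiction.
\end{proof}

\subsection{Simple tori}

The following argument is that of \cite[Appendix]{Voi02}, with one extra step, which removes the hypotheses on Hodge classes in dimension three.

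\begin{lemma}\label{lem:simple}
Let $T$ be a three-dimensional torus that contains no curves or surfaces.
Then every reflexive sheaf on $T$ is locally free, and every map of vector bundles on $T$ has constant rank.
\end{lemma}
\begin{proof}
Every coherent sheaf is locally free outside a finite set, so it is reflexive if it has depth at least two at every point.
Let $\sG$ be reflexive of rank $r$, and argue by induction on $r$.

Suppose that $\sG$ has a saturated subsheaf $\sG'$ with $0<\rk\sG'<r$.
Then $\sG'$ is reflexive, and so is locally free.
The quotient then has depth at least two, so it is locally free too, and hence so is $\sG$.

Otherwise $\sG$ is stable with respect to every K\"ahler class $\omega$.
Let $\Delta=2rc_2(\sG)-(r-1)c_1(\sG)^2$.
By Bando and Siu \cite[Corollary~3]{BS94}, we have $\Delta\cdot\omega\geq0$, and equality implies that $\sG$ is locally free.
The rational alternating form $(u,v)\mapsto\int_T\Delta uv$ on $\HH^1(T)$ is compatible with the Hodge structure.
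It satisfies $i\int_T\Delta\beta\bar\beta\geq0$ for holomorphic $\beta$, since $i\beta\wedge\bar\beta$ is a limit of K\"ahler forms.
As $T$ has no non-zero proper subtori, the form is either zero or non-degenerate.
In the second case it would be a polarisation, and $T$ would be projective.
So $\Delta=0$, and $\sG$ is locally free.

Finally, the kernel of a map of vector bundles is reflexive, hence locally free.
The image then has depth at least two, and so is locally free.
The same then follows for the cokernel.
\end{proof}

\begin{corollary}\label{cor:simple}
A simple K\"ahler threefold $X$ lacks vector bundles.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:known}(e), there are generically finite surjections $X\xleftarrow{\pi}\tilde X\xrightarrow{h}T$, where $T$ is a torus and $h$ is bimeromorphic.
The torus $T$ is simple, so, by translation, it contains no curves or surfaces.
A general $x\in X$ is the image of a point $\tilde x$ at which $\pi$ and $h$ are both local isomorphisms.
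Let $y=h(\tilde x)$.
Near $y$, the functor $\Phi=Rh_*L\pi^*$ is simply transport along these isomorphisms.

A map of vector bundles with cokernel $\CC_x$ would give, after applying $h_*\pi^*$ and taking double duals, a map of vector bundles on $T$ whose rank drops at $y$.
This contradicts Lemma~\ref{lem:simple}.

The same lemma shows that $\sG\mapsto\sG^{**}$ is exact on $T$, since a complex of vector bundles that is exact outside a finite set is exact.
By the snake lemma,
\[
\nu(\sG)=\operatorname{length}\Ker(\sG\to\sG^{**})_y-\operatorname{length}\Coker(\sG\to\sG^{**})_y
\]
defines a homomorphism on $K_0(T)$.
Then $\nu\Phi$ vanishes on vector bundles, and takes the value $1$ on $\CC_x$.
\end{proof}

\section{The classification}\label{sec:classify}

\subsection{Elliptic fibrations}

\begin{theorem}\label{thm:elliptic}
Let $X$ be a K\"ahler manifold with $d(X)\geq2$.
Suppose that some K\"ahler modification $X'$ of $X$ has a fibration $f\colon X'\to B$, with elliptic general fibre and no multisection, where $B$ is a projective manifold or a K\"ahler surface.
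Then $X$ lacks vector bundles.
\end{theorem}
\begin{proof}
Every divisor in $B$ is a projective variety.
If $f$ had a multisection over a divisor through a very general point, then Theorem~\ref{thm:known}(a) would give a Moishezon divisor through a very general point of $X$.
Since $d(X)\geq2$, this does not happen.

We first show that the $j$-invariant, which is a meromorphic function on $B$, is constant.
Suppose not.
After blowing up, we may assume that $j\colon B\to\mathbb P^1$ is holomorphic.
Let $\Gamma$ be a component of a general fibre of $j$, so that $\Gamma$ and $X'_\Gamma$ are manifolds.
Over a small ball $U$ in the smooth locus of $f$, write $X'_U=(U\times\CC)/(\mathbb Z+\tau\mathbb Z)$, with fibre coordinate $z$.
A holomorphic $2$-form on $X'$ pulls back to
\[
\sigma=\d z\wedge\beta+\rho,
\]
where $\beta$ and $\rho$ are forms on $U$ depending on $z$.
Invariance under the lattice shows that $\beta$ is doubly periodic, hence independent of $z$, and that
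\[
\rho(z+1)=\rho(z),\qquad\rho(z+\tau)=\rho(z)-\d\tau\wedge\beta.
\]
So $\partial_z\rho$ is independent of $z$, and then zero by the first equation.
The second gives $\d\tau\wedge\beta=0$, so $\beta$ vanishes on $\Gamma$.
Thus $\sigma$ restricts on $X'_\Gamma$ to the pullback of a $2$-form on a dense open subset of $\Gamma$.
This form extends holomorphically to $\Gamma$, being a constant multiple of the pushforward of $\sigma\wedge\omega$ for a K\"ahler form $\omega$.

Let $\alpha$ be the restriction to $X'_\Gamma$ of a class in $\HH^2(X',\QQ)$ that has degree one on the fibres.
We have just shown that $\alpha^{2,0}=f^*\phi$ for some $\phi$, and so $f_*(\alpha^2)^{2,0}=2\phi$.
As in \cite[\S3]{CH24}, it follows that $\alpha-\frac12f^*f_*(\alpha^2)$ is a Hodge class of degree one on the fibres.
By the Lefschetz $(1,1)$-theorem and Lemma~\ref{lem:degree}, there is a multisection over $\Gamma$.
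This is a contradiction.

So $j$ is constant, and the monodromy is finite.
Lemma~\ref{lem:model} gives a standard torus bundle $Y\to\tilde B$, where $\tilde B$ is again projective or a surface.
It has no multisection, and $d(Y)=d(X)\geq2$.
By the first paragraph, applied to $Y$, we have $k(b)\leq\dim\tilde B-2$ for very general $b$.
We conclude by Theorems~\ref{thm:gv} and~\ref{thm:transfer}.
\end{proof}

\subsection{Threefolds}

The geometric case distinctions in the next two lemmas are familiar from the classification of non-algebraic K\"ahler threefolds \cite{Fuj83a,CP00}.

\begin{lemma}\label{lem:d2}
Let $X$ be a K\"ahler threefold with $d(X)=2$.
If some line bundle has non-zero degree on the general fibre of the coreduction, then $X$ has a projective fibration onto a normal surface without curves.
Otherwise, $X$ lacks vector bundles.
\end{lemma}
\begin{proof}
Resolve the coreduction to a fibration $f\colon X'\to R$ onto a smooth K\"ahler surface, by blow-ups whose centres miss the general fibre.
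If every line bundle has degree zero on that fibre, then the fibre is elliptic and there is no multisection, so Theorem~\ref{thm:elliptic} applies.

Suppose instead that $L$ is a line bundle on $X$ of positive degree on the general fibre.
The preimage of a curve through a very general point of $R$ would contain a Moishezon surface through a very general point of $X$.
So $a(R)=0$.
The minimal model of $R$ is then a torus without curves, or a K3 surface whose curves form finitely many ADE configurations \cite{BHPV04}.
Contracting these gives a normal surface $S$ without curves, which is K\"ahler \cite{Fuj83b}.
The fibres of $X'\to X$ are connected and projective, so they map to points of $S$.
We thus have a fibration $X\to S$, for which $L$ is relatively big.
It is projective by Theorem~\ref{thm:known}(d).
\end{proof}

\begin{lemma}\label{lem:d3}
A K\"ahler threefold $X$ with $d(X)=3$ lacks vector bundles.
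\end{lemma}
\begin{proof}
By Corollary~\ref{cor:simple}, we may assume that $X$ is not simple.
No curve passes through a very general point, so $X$ contains infinitely many surfaces, and hence has a non-constant meromorphic function \cite{Kra75}.
This gives a fibration $f\colon X'\to C$ from a K\"ahler modification of $X$ onto a curve.
A very general fibre $X'_c$ is not covered by curves, so it has algebraic dimension zero, and is a blow-up of a K3 surface or of a torus.

The image of $\HH^2(X')\to\HH^2(X'_c)$ is a Hodge substructure whose real span contains a K\"ahler class.
It is not of type $(1,1)$, as $X'_c$ is not projective.
So the generator $\sigma$ of $\HH^{2,0}(X'_c)$ extends to $X'$.
In particular, the Hodge structure on $\HH^2$ of the smooth fibres is locally constant.

Suppose that the minimal model of $X'_c$ is a K3 surface.
Its second integral cohomology is one of countably many sublattices of that of $X'_c$.
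By the Torelli theorem, uncountably many fibres are therefore bimeromorphic to a single K3 surface $S$.
Some component $\mathcal T$ of the cycle space of $S\times X'$ contains the graphs of bimeromorphic maps from $S$ to uncountably many fibres.
The general member of $\mathcal T$ is irreducible and homologous to such a graph, and so is itself the graph of a bimeromorphic map from $S$ to a fibre.
Since $S$ has only countably many bimeromorphic self-maps, $\mathcal T$ is a curve.
We obtain a dominant meromorphic map $S\times\mathcal T\dashrightarrow X$, so $d(X)\leq2$, which is a contradiction.

So $X'_c$ is a blow-up of a torus without curves.
The monodromy fixes the real and imaginary parts of $\sigma$, as well as a K\"ahler class.
These span a maximal positive-definite subspace of $\HH^2(X'_c,\mathbb R)$, so the monodromy on $\HH^2$ is finite.
Since $\bigwedge^2\HH^1$ embeds in $\HH^2$, the monodromy on $\HH^1$ is finite too.
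Lemma~\ref{lem:model} now gives a standard torus bundle $Y$ over a curve, whose fibre has no curves.
It has no multisection, because the translates of one would cover $Y$, whereas $d(Y)=3$.
We conclude by Lemma~\ref{lem:gv2} and Theorem~\ref{thm:transfer}.
\end{proof}

\subsection{Equivalences}

\begin{theorem}\label{thm:main}
Let $X$ be a compact K\"ahler manifold of dimension $n$, and suppose that $n=3$ or that $a(X)\geq n-1$.
Then the following are equivalent.
\begin{enumerate}[(i)]
\item Every coherent sheaf on $X$ has a finite resolution by holomorphic vector bundles.
\item The classes of holomorphic vector bundles span $K_0(X)\otimes\QQ$.
\item The ideal sheaf of every point is a quotient of a holomorphic vector bundle.
\item Either $X$ is projective, or it fibres over a curve with projective general fibre, or it has a projective fibration onto a normal surface without curves.
\end{enumerate}
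If these conditions fail, then \textup{(iii)} fails at a very general point.
\end{theorem}
\begin{proof}
Clearly (i) implies (ii) and (iii), and (iv) implies (i) by Theorems~\ref{thm:curve} and~\ref{thm:surface}.
It remains to show that $X$ lacks vector bundles if (iv) fails, in which case $d(X)\geq2$.
For $n=3$, this follows from Lemmas~\ref{lem:d2} and~\ref{lem:d3}.
Otherwise $a(X)=n-1$, since a Moishezon K\"ahler manifold is projective.
The algebraic reduction of $X$ is then an elliptic fibration over a projective manifold \cite[Theorem~12.4]{Uen75}.
It has no multisection, by Theorem~\ref{thm:known}(a), so Theorem~\ref{thm:elliptic} applies.
\end{proof}

\begin{corollary}
Let $\pi\colon\tilde X\dashrightarrow X$ be a dominant meromorphic map of K\"ahler threefolds.
Then $\tilde X$ has the resolution property if and only if $X$ does.
\end{corollary}
\begin{proof}
We may assume that $\pi$ is holomorphic.
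By Theorem~\ref{thm:curve}, Theorem~\ref{thm:surface}, and Lemmas~\ref{lem:d2} and~\ref{lem:d3}, a K\"ahler threefold has the resolution property if and only if either $d\leq1$, or $d=2$ and some line bundle has non-zero degree on the general fibre of the coreduction.
We know that $d(\tilde X)=d(X)$.
If this number is $2$, then the preimage of a very general fibre of the coreduction of $X$ is a union of homologous fibres of that of $\tilde X$.
So the condition on degrees is preserved by pulling back and pushing forward first Chern classes.
\end{proof}

\begin{corollary}
A complex torus $T$ of dimension three has the resolution property if and only if it is an abelian variety, or contains an abelian surface, or is isogenous to a product of tori of smaller dimension.
\end{corollary}
\begin{proof}
The general fibre of a fibration of $T$ is a translate of a subtorus.
So the second case of Theorem~\ref{thm:main}(iv) occurs exactly when $T$ contains an abelian surface.
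In the third case, $T$ contains an elliptic curve $E$ on which some line bundle $L$ has non-zero degree.
The kernel of the map $T\to\Pic^0(E)$ defined by $L$ is then a complement to $E$, up to isogeny.
Conversely, suppose that $T$ is isogenous to $E\times S$.
If $S$ contains a curve, then it contains an elliptic curve or is algebraic, and $T$ contains an abelian surface.
Otherwise, $T\to T/E$ is a projective fibration onto a surface without curves.
\end{proof}

\begin{example}
Let $A$ be a simple abelian variety, and let $B\to A$ be a generically finite map onto its image, where $B$ is a projective manifold of dimension at least two.
Let $E=\CC/\Lambda$ be an elliptic curve.
Each $\eta\in\HH^1(A,\OO_A)$ defines an extension $T_\eta$ of $A$ by $E$, and so a K\"ahler manifold $X_\eta=B\times_AT_\eta$.

If $\eta$ lies in the countable dense image of $\HH^1(A,\Lambda\otimes\QQ)$, then $X_\eta$ is projective.
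For every other $\eta$, the only curves in $T_\eta$ are the translates of $E$.
Then $d(X_\eta)=a(X_\eta)=\dim B$, and $X_\eta$ lacks vector bundles.
So the resolution property is neither open nor closed in this family of deformations of $B\times E$, all of which are fibre bundles with projective base and projective fibre.
Taking $B$ of general type gives examples of Kodaira dimension $n-1$ in every dimension $n\geq3$.
\end{example}

\begin{remark}
Our results do not classify the K\"ahler manifolds with $n\geq4$ and $a(X)\leq n-2$ that have the resolution property.
In particular, we do not know whether a very general hyperk\"ahler fourfold has it.
\end{remark}

\end{document}
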